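\documentclass[a4paper,11pt]{article}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,fullpage,tcolorbox,hyperref}
\newcommand{\E}{\mathbb E}
\renewcommand{\Pr}{\mathbb P}
\newcommand{\R}{\mathbb R}
\newcommand{\eps}{\varepsilon}
\newcommand{\dd}{\mathbf d}
\newcommand{\rr}{\mathbf r}
\newcommand{\ind}[1]{\mathbf 1\{#1\}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\DeclareMathOperator{\tr}{Tr}
\DeclareMathOperator{\supp}{supp}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}{Lemma}
\theoremstyle{remark}
\newtheorem{remark}{Remark}

\title{Covariance Estimation: Optimal Robust Guarantees at All Scales\\ and the Bai--Yin Rate under Four Moments}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We construct a covariance estimator for heavy-tailed, adversarially corrupted data whose error relative to $\Sigma+\lambda I$ has the optimal order at all scales $\lambda$ at once, for as long as that error is below a constant. It needs only $p>2$ moments, and its only inputs besides the sample are the corruption and confidence levels. The largest scale gives the known operator norm bound. The other scales give relative error bounds for individual directions and eigenvalues. We also prove a sharp dimension-free bound for the sample covariance matrix for all $2<p\le4$. It removes the logarithmic factor from a theorem of Tikhomirov and settles the case $p=4$ of the non-asymptotic Bai--Yin theorem, left open by Abdalla and Zhivotovskiy.
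\end{abstract}

\section{Introduction}

Much of the non-asymptotic theory of covariance estimation concerns two questions. The first asks how few moments the sample covariance matrix needs in order to converge at the rate $\sqrt{d/N}$ of Bai and Yin \cite{BY}, where $d$ is the dimension and $N$ the sample size. After a long line of work \cite{Bou,ALPT,Ver,MP,GLPT}, Tikhomirov \cite{Tik} showed that $p>4$ moments suffice. For $2<p\le4$ his bound carries a logarithmic factor.

The second question, which goes back to Catoni \cite{Cat}, asks what the best estimator can do when the data are heavy-tailed and some of them have been tampered with. The benchmark is the Gaussian bound of Koltchinskii and Lounici \cite{KL}, stated in terms of the effective rank $\rr(\Sigma)=\tr(\Sigma)/\|\Sigma\|$. Following \cite{CG,MZ}, Abdalla and Zhivotovskiy \cite{AZ} proved that under $L_p-L_2$ norm equivalence with $p\ge4$, and with an $\eta$-fraction of corrupted points, the optimal operator norm error at confidence $1-\delta$ is of order
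\begin{equation}\label{eq:AZ}
\|\Sigma\|\Big(\sqrt{\frac{\rr(\Sigma)+\log(1/\delta)}{N}}+\eta^{1-2/p}\Big).
\end{equation}
Oliveira and Rico \cite{OR} obtained this in parallel with an estimator that knows only $\eta$ and $\delta$, and they also covered $p<4$. Tensors are treated in \cite{ORT}.

The rate \eqref{eq:AZ} cannot be lowered, but it is silent about every direction whose variance is below it. For Gaussian data the sample covariance matrix estimates many such directions well. We show that a single robust estimator does so too:
\begin{itemize}
\item It has the optimal relative error at each scale of the spectrum, with no logarithmic factors.
\item It has the optimal dependence on $\eta$ at each scale, for every $p>2$.
\item It is not told $p$, the moment constants, the scale, or anything about $\Sigma$.
\end{itemize}

Let $X\in\R^d$ have zero mean and covariance $\Sigma\ne0$. For $p\ge2$, let $\kappa(p)$ be the least constant with
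\begin{equation}\label{eq:equiv}
(\E|\ip Xv|^p)^{1/p}\le\kappa(p)(\E\ip Xv^2)^{1/2}\qquad\text{for all }v\in\R^d.
\end{equation}
An \emph{$\eta$-corrupted sample} $\widetilde X_1,\dots,\widetilde X_N$ differs from independent copies $X_1,\dots,X_N$ of $X$ in at most $\eta N$ places. The changes may depend on the whole sample. For $\lambda>0$ and $q=\min\{p,4\}$, put
\[
\dd(\lambda)=\tr\big(\Sigma(\Sigma+\lambda I)^{-1}\big),\qquad
\eps(\lambda)=\kappa(q)^2\Big(\frac{\dd(\lambda)+\log(e/\delta)}N\Big)^{1-2/q}+\kappa(p)^2\eta^{1-2/p}.
\]

\begin{theorem}\label{thm:main}
There are absolute constants $c,C>0$ with the following property. For all $\eta\in[0,1]$ and $\delta\in(0,1)$ there is a positive semi-definite estimator $\widehat\Sigma$, depending only on the $\eta$-corrupted sample, $\eta$ and $\delta$, such that whenever $p>2$ and $\kappa(p)<\infty$, with probability at least $1-\delta$,
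\[
\big\|(\Sigma+\lambda I)^{-1/2}(\widehat\Sigma-\Sigma)(\Sigma+\lambda I)^{-1/2}\big\|\le C\eps(\lambda)
\]
simultaneously for all $\lambda>0$ with $\eps(\lambda)\le c$.
\end{theorem}

Since $\dd(\|\Sigma\|)\le\rr(\Sigma)$, the single value $\lambda=\|\Sigma\|$ gives \eqref{eq:AZ}. Let $\sigma^2(u)=u^\top\Sigma u$, and let $\lambda_j(\cdot)$ denote the $j$-th largest eigenvalue. Taking $\lambda=\sigma^2(u)$ and $\lambda=\lambda_j(\Sigma)$, we get on the same event
\begin{equation}\label{eq:dir}
\Big|\frac{u^\top\widehat\Sigma u}{\sigma^2(u)}-1\Big|\le2C\eps(\sigma^2(u)),\qquad
\Big|\frac{\lambda_j(\widehat\Sigma)}{\lambda_j(\Sigma)}-1\Big|\le2C\eps(\lambda_j(\Sigma))
\end{equation}
for all unit vectors $u$ and indices $j$ for which the corresponding $\eps$ is at most $c$. Section \ref{sec:opt} discusses optimality. The closest earlier bounds of this kind all assume four moments and no corruption:
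\begin{itemize}
\item \textbf{Regularized norms.} Ostrovskii and Rudi \cite{OsR} use the norm of Theorem \ref{thm:main} for one prescribed $\lambda$. Their estimator is efficient, but its error has extra logarithmic factors and it is tuned with parameters of the distribution.
\item \textbf{Relative error.} Giulini \cite{Giu} proves the first bound in \eqref{eq:dir} with $\tr(\Sigma)/\sigma^2(u)+\log\log N$ in place of $\dd(\sigma^2(u))$, given bounds on $\kappa(4)$ and $\tr(\Sigma)$.
\item \textbf{Direction dependent accuracy.} With $k\sim\log(1/\delta)$, Abdalla and Mendelson \cite{AM} bound $|u^\top(\widehat\Sigma-\Sigma)u|$, up to a factor depending on $\kappa(4)$, by
\[
\sigma^2(u)\sqrt{k/N}+\max\big\{\sigma(u),\sqrt{\lambda_k(\Sigma)}\big\}\sqrt{\textstyle\sum_{i\ge k/2}\lambda_i(\Sigma)/N}.
\]
As $\dd(\lambda)\le k+\lambda^{-1}\sum_{i>k}\lambda_i(\Sigma)$, the bound \eqref{eq:dir} replaces the maximum by $\sigma(u)$ in its range of validity. (The lower bound for the other branch of the maximum is proved in \cite[Section 2]{AM} for a remainder that is constant in $u$, so it does not apply here.)
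\end{itemize}
For example, let $\lambda_j(\Sigma)=j^{-2}$, with $\delta$ and $\kappa(4)$ fixed and $\eta=0$. The bounds of \cite{AZ,OR,AM} determine $\lambda_j(\Sigma)$ up to a constant factor for $j\lesssim N^{1/4}$, and that of \cite{Giu} for $j\lesssim N^{1/2}$. Theorem \ref{thm:main} gives relative error $O(\sqrt{j/N})$ for all $j$ up to a constant multiple of $N$.

Our second result answers the first question throughout the remaining range of $p$.

\begin{theorem}[Bai--Yin type theorem for $2<p\le4$]\label{thm:BY}
Let $2<p\le4$, $\nu>0$ and $r\ge1$. Let $X_1,\dots,X_N$ be independent copies of a random vector $X$ with
\[
\sup_{\|v\|\le1}(\E|\ip Xv|^p)^{1/p}\le\nu,\qquad(\E\|X\|^p)^{1/p}\le\nu\sqrt r.
\]
Then, with probability at least $1-1/(2r)$,
\[
\Big\|\frac1N\sum_{i=1}^NX_i\otimes X_i-\E X\otimes X\Big\|\le C(p)\Big(\frac{\max_{i\le N}\|X_i\|^2}N+\nu^2\Big(\frac rN\Big)^{1-2/p}\Big),
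\]
where $C(p)$ depends only on $p$. The inequality also holds with expectations taken on both sides.
\end{theorem}

Applying Minkowski's inequality to $\|X\|^2=\sum_j\ip X{e_j}^2$ shows that \eqref{eq:equiv} implies
\begin{equation}\label{eq:mink}
(\E\|X\|^p)^{1/p}\le\kappa(p)(\E\|X\|^2)^{1/2}.
\end{equation}
So under \eqref{eq:equiv} one may take $\nu^2=\kappa(p)^2\|\Sigma\|$ and $r=\rr(\Sigma)$. For $\Sigma=I$ this is \cite[Theorem 1]{Tik} without its factor $\log^4(N/d)$, which Tikhomirov suspected to be excessive.

\begin{remark}
Let $p=4$ and $X_i'=X_i\ind{\|X_i\|\le(N\tr(\Sigma)\|\Sigma\|)^{1/4}}$. Theorem \ref{thm:BY} gives, for every $N$ and with an absolute constant $C$,
\[
\E\Big\|\frac1N\sum_{i=1}^N(X_i'\otimes X_i'-\E X_i'\otimes X_i')\Big\|\le C\kappa(4)^2\|\Sigma\|\sqrt{\frac{\rr(\Sigma)}N}.
\]
In \cite[Theorem 2]{AZ} this is proved for $p>4$, with a constant that diverges as $p\to4$. The case $p=4$ is recorded in \cite[Remark 1]{AZ} as open even for $\Sigma=I$.
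\end{remark}

\paragraph{On the range of scales.} The zero matrix has relative error at most $1$ at every scale. Hence the condition $\eps(\lambda)\le c$ excludes only those $\lambda$ where the bound would be trivial up to a constant. The estimator does not know where this range ends.

\paragraph{Practical considerations.} Like those of \cite{AZ,OR,AM}, the estimator of Theorem \ref{thm:main} is not known to be computable in polynomial time.

\paragraph{Technical overview.} Both proofs use the variational method with Gaussian smoothing of Catoni and Giulini \cite{CG,Giu}, in the forms developed in \cite{Zhi,AZ,OR}. For Theorem \ref{thm:BY} we sort the observations into dyadic shells according to their norms. Smoothing controls all but a few large projections in each shell. To those few we apply Tikhomirov's scheme of coloring, sparsifying and halving \cite{Tik}, with the sparsification done by Maurey's empirical method \cite{Pis}. The new point is that in the $\ell$-th shell the logarithmic loss is of order $\ell$, while the gain is exponential in $\ell$. For Theorem \ref{thm:main} we start from directional trimmed means \cite{LM,Men,OR}. The new steps are a self-consistent choice of the trimming level at each scale and a way to merge all scales into one matrix without knowing their errors. The merging adapts the $K$-divisibility argument of interpolation theory \cite{BK}.

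\paragraph{Structure of the paper.} Theorem \ref{thm:BY} is proved in Section \ref{sec:BY} and Theorem \ref{thm:main} in Section \ref{sec:main}. Section \ref{sec:opt} contains the lower bounds.

\paragraph{Notation.} We write $\|\cdot\|$ for the Euclidean and operator norms, $\preceq$ for the semi-definite order, and $g$ for a standard Gaussian variable independent of everything else. Constants $c,C$ are absolute, $C(p)$ depends only on $p$, and all may change between lines. For $a\in\R_+^N$, the sequence $a_1^*\ge a_2^*\ge\dots$ is its rearrangement, with $a_i^*=0$ for $i>N$. We use the Paley--Zygmund inequality in the form $\Pr(\xi^2\ge t\E\xi^2)\ge(1-t)^2(\E\xi^2)^2/\E\xi^4$ for $0<t<1$.

\section{Proof of Theorem \ref{thm:BY}}\label{sec:BY}

We first prove a normalized statement.

\begin{proposition}\label{prop:norm}
Let $2<p\le4$ and let $r\ge r_0(p)$ be a power of two. Let $Y_1,\dots,Y_N$ be independent copies of a vector $Y$ with
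\begin{equation}\label{eq:norm}
\sup_{\|v\|\le1}N\E|\ip Yv|^p\le r,\qquad N\E\|Y\|^p\le r^{1+p/2},\qquad\|Y\|^2\le r.
\end{equation}
Then $Z=\|\sum_i(Y_i\otimes Y_i-\E Y\otimes Y)\|$ satisfies $\E Z\le C(p)r$ and $\Pr(Z>C(p)r)\le r^{-2}$.
\end{proposition}

Throughout the section, $r_0(p)\ge4$ is taken large enough. As in \cite{AZ}, we split
\[
Z\le\underbrace{\sup_{\|v\|\le1}\sum_i\ip{Y_i}v^2\ind{|\ip{Y_i}v|>2}}_{\text{peaky part }\Pi}+\underbrace{\sup_{\|v\|\le1}\Big|\sum_i\min\{\ip{Y_i}v^2,4\}-N\E\ip Yv^2\Big|}_{\text{spread part}}.
\]
The one external tool is the following inequality; see \cite[Proposition 2.1]{CG}.

\begin{lemma}\label{lem:PB}
Let $Y_1,\dots,Y_N$ be independent copies of $Y$, let $F(y,\theta)$ be bounded and measurable, and let $\mu$ be a probability measure on the parameters $\theta$. For $t>0$, with probability at least $1-e^{-t}$, every probability measure $\rho\ll\mu$ satisfies
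\[
\sum_i\E_\rho F(Y_i,\theta)\le N\E_\rho\log\E_Ye^{F(Y,\theta)}+\mathcal{KL}(\rho,\mu)+t.
\]
\end{lemma}

\subsection{The peaky part}

The next lemma is a version of the counting lemma of \cite{OR}. It holds for any random vector $Y$.

\begin{lemma}\label{lem:count}
Let $\tau,\beta,t>0$. With probability at least $1-e^{-t}$, for all $\|v\|\le1$,
\[
|\{i:|\ip{Y_i}v|>2\tau\}|\le4N\Pr(|\ip Yv|>\tau)+4N\Pr(|g|\|Y\|>\tau\sqrt\beta)+\beta+2t.
\]
\end{lemma}
\begin{proof}
Use Lemma \ref{lem:PB} with $\mu=\mathcal N(0,I/\beta)$, $\rho=\mathcal N(v,I/\beta)$ and $F=\ind{|\ip y\theta|>2\tau}$. Then $\mathcal{KL}(\rho,\mu)\le\beta/2$ and $\log\E_Ye^F\le2\E_YF$. Under $\rho$, the variable $\ip y\theta$ has the law of $\ip yv+g\|y\|/\sqrt\beta$. So $\E_\rho\E_YF$ is at most the sum of the two probabilities in the statement. By symmetry, $\E_\rho F(y,\theta)\ge1/2$ whenever $|\ip yv|>2\tau$.
\end{proof}

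Now assume \eqref{eq:norm}. For integers $0\le\ell\le\log_2\sqrt r$, define
\[
S_\ell=\{i:2^{-\ell-1}\sqrt r<\|Y_i\|\le2^{-\ell}\sqrt r\},\qquad k_\ell=2^{12-\ell}r,\qquad n_\ell=2^{12+4\ell}r.
\]
The shells $S_\ell$ contain every $i$ with $\|Y_i\|\ge1$. Markov's inequality gives $\E|S_\ell|\le2^{p(\ell+1)}r\le n_\ell$, and $n_\ell\le2^{12}r^3$. For a set of indices $S$, let
\[
f(k,S)=\max_{J\subset S,\ |J|\le k}\Big\|\sum_{i\in J}Y_i\otimes Y_i\Big\|.
\]

\begin{lemma}\label{lem:shell}
For each $\ell$, with probability at least $1-r^{-8}$,
\[
f(k_\ell,S_\ell)\le C(p)(\ell+1)2^{-\ell(1-2/p)}r.
\]
\end{lemma}
\begin{proof}
Put $L=2^{-\ell}\sqrt r$, $\gamma=(p-2)/(4p)$ and $H=Lr^{1/2-\gamma}$.

\emph{Step 1: coloring.} Join distinct $i,j\in S_\ell$ if $|\ip{Y_i}{Y_j}|>H$. Given $Y_i$ with $\|Y_i\|\le L$, the other indices satisfy this inequality independently, each with probability at most $(L/H)^pr/N=r^{-p\gamma}/N$. Let $\chi=\lceil12/(p\gamma)\rceil$. Some vertex has degree at least $\chi$ with probability at most $n_\ell r^{-p\gamma\chi}\le2^{12}r^{-9}$. Otherwise $S_\ell$ splits into $\chi$ classes, none containing an edge.

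\emph{Step 2: sparse integer combinations.} Let $a=1/960$. For each power of two $k\in[r^{\gamma/2},k_\ell]$, put
\[
\Lambda_k=\log(en_\ell/k),\qquad m=m_k=\lfloor ak/\Lambda_k\rfloor.
\]
As $1\le\Lambda_k\le C\log r$, we have $m\ge ak/(2\Lambda_k)$ for $r\ge r_0(p)$. Write $w_\theta=\sum_j\theta_jY_j$. For a large absolute constant $K$, consider the event that
\begin{equation}\label{eq:sparse}
\big|\{i\notin\supp\theta:|\ip{Y_i}{w_\theta}|>K(r/k)^{1/p}\|w_\theta\|\}\big|<ak
\end{equation}
for all $\theta\in\mathbb Z^N$ with $\|\theta\|_1\le m$ and $\supp\theta\subset S_\ell$.

Fix $\theta$ and condition on $(Y_j)_{j\in\supp\theta}$. The left side of \eqref{eq:sparse} is then binomial with mean at most $k/K^2$. By Chernoff's bound, \eqref{eq:sparse} fails with probability at most $(e/(aK^2))^{ak}\le e^{-4k}$. A given support carries at most $4^m$ of the vectors $\theta$. Hence the expected number of them supported in $S_\ell$ is at most
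\[
4^m\sum_{j\le m}\frac{n_\ell^j}{j!}\le\Big(\frac{4en_\ell}m\Big)^m\le(4\Lambda_ke^{\Lambda_k})^{k/\Lambda_k}\le e^{3k},
\]
where we used $m\le k/\Lambda_k\le n_\ell$. So the event fails with probability at most $e^{-k}$. The events of Steps 1 and 2 hold for all $k$ together with probability at least $1-r^{-8}$. We now fix a sample for which they hold.

\emph{Step 3: sparsification.} Fix a color class $\mathcal C$ and let $f=f(k_\ell,\mathcal C)$. Let $G$ be the Gram matrix of $(Y_i)_{i\in\mathcal C}$ with its diagonal set to zero, so that $|G_{ij}|\le H$. For $k$ as in Step 2 and a large absolute constant $C_0$, put
\[
\tau_k=C_0\Big(\Lambda_kH/\sqrt k+\sqrt{\Lambda_k(f+L^2)}\,(r/k)^{1/p}\Big).
\]
We claim that \emph{if $J\subset\mathcal C$, $|J|\le k$, $\supp z\subset J$ and $\|z\|\le1$, then $|(Gz)_i|>\tau_k$ for at most $k/4$ indices $i\in J$.}

Call such indices bad, and suppose there are more than $k/4$. Let $\theta$ be the sum of $m$ independent random vectors, each equal to $\operatorname{sign}(z_j)e_j$ with probability $|z_j|/\sqrt k$ and to $0$ with the remaining probability. This is possible since $\|z\|_1\le\sqrt k$. In this step, expectations refer to $\theta$ only. We have $\E\theta=mz/\sqrt k$ and
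\[
\E\|w_\theta\|^2\le m^2f/k+mL^2\le m(f+L^2).
\]
For a bad $i$, the variable $\xi=(G\theta)_i$ is a sum of independent terms bounded by $H$, and $|\E\xi|>m\tau_k/\sqrt k\ge H$. If $V$ is its variance, then
\[
\E(\xi-\E\xi)^4\le3V^2+4H^2V\le3(\E\xi^2)^2,
\]
and so $\E\xi^4\le(1+3^{1/4})^4(\E\xi^2)^2\le29(\E\xi^2)^2$. By Paley--Zygmund, $|\xi|\ge|\E\xi|/2$ with probability at least $1/60$. By Markov's inequality, with probability at least $1/120$ we have both
\[
|(G\theta)_i|>\frac{m\tau_k}{2\sqrt k}\qquad\text{and}\qquad\|w_\theta\|^2\le120m(f+L^2).
\]
Averaging over the bad indices, some value of $\theta$ satisfies both inequalities for at least $k/480=2ak$ of them. At least $ak$ of these lie outside $\supp\theta$, and for them $(G\theta)_i=\ip{Y_i}{w_\theta}$. Now \eqref{eq:sparse} forces
\[
\tau_k<2K(r/k)^{1/p}\sqrt{120(k/m)(f+L^2)}.
\]
Since $k/m\le2\Lambda_k/a$, this is false when $C_0$ is large. The claim follows.

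\emph{Step 4: halving.} Let $\Phi(k)$ be the largest norm of a principal submatrix of $G$ of size at most $k$. Take unit vectors $x,z$ supported on a set $J\subset\mathcal C$ with $|J|\le k$. Let $E$ be the set of bad indices for $z$, and let $x_E$ be the restriction of $x$ to $E$. Let $E'$ be the set of bad indices for $x_E$. Then
\[
x^\top Gz\le\sqrt k\,\tau_k+x_E^\top Gz\le2\sqrt k\,\tau_k+x_E^\top Gz_{E'},\qquad|E\cup E'|\le k/2.
\]
Thus $\Phi(k)\le\Phi(k/2)+2\sqrt k\,\tau_k$. Iterate from $k_\ell$ until $k<r^{\gamma/2}$, and then use $\Phi(k)\le kH$. This gives
\[
\Phi(k_\ell)\le H(r^{\gamma/2}+C\log^2r)+2C_0\sqrt{f+L^2}\sum_k\sqrt{\Lambda_k}\,k^{1/2-1/p}r^{1/p}.
\]
The first term is at most $Hr^\gamma=2^{-\ell}r$. For $k=2^{-j}k_\ell$ we have $\Lambda_k\le1+5\ell+j$. So the sum is at most $C(p)\sqrt Q$, where $Q=(\ell+1)2^{-\ell(1-2/p)}r$.

The Gram matrix of $(Y_i)_{i\in J}$ has the same norm as $\sum_{i\in J}Y_i\otimes Y_i$. Therefore
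\[
f\le L^2+\Phi(k_\ell)\le2Q+C(p)\sqrt{Q(f+Q)},
\]
which gives $f\le C(p)Q$. Summing over the $\chi$ classes finishes the proof.
\end{proof}

\begin{lemma}\label{lem:peaky}
We have $\Pr(\Pi>C(p)r)\le r^{-6}$ and $\E\Pi\le C(p)r$.
\end{lemma}
\begin{proof}
Let
\[
A_\ell(v)=\{i:\|Y_i\|\le2^{-\ell}\sqrt r,\ |\ip{Y_i}v|>2\cdot2^{\ell/p}\}.
\]
Apply Lemma \ref{lem:count} to $Y'=Y\ind{\|Y\|\le2^{-\ell}\sqrt r}$ with $\tau=2^{\ell/p}$ and $\beta=t=2^{-\ell}r$. By \eqref{eq:norm}, $N\Pr(|\ip{Y'}v|>\tau)\le2^{-\ell}r$. Since $\tau\ge1$ and $\E g^{10}=945$,
\[
N\Pr(|g|\|Y'\|>\tau\sqrt\beta)\le945\,\beta^{-5}r^{1+p/2}(2^{-\ell}\sqrt r)^{10-p}=945\cdot2^{-\ell(5-p)}r\le945\cdot2^{-\ell}r.
\]
So with probability at least $1-e^{-\sqrt r}$ we have $|A_\ell(v)|\le k_\ell$ for all $\|v\|\le1$. With probability at least $1-r^{-6}$, this and Lemma \ref{lem:shell} hold for every $\ell$.

Fix $v$ and an index $i$ with $|\ip{Y_i}v|>2$. Then $i\in S_\ell$ for some $\ell$, and $2\cdot2^{j/p}<|\ip{Y_i}v|\le2\cdot2^{(j+1)/p}$ for some integer $j\ge0$. If $j\le\ell$, then $i\in A_j(v)$ and $\ip{Y_i}v^2\le8\cdot2^{2j/p}$. If $j>\ell$, then $i\in A_\ell(v)\cap S_\ell$. Consequently,
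\[
\Pi\le8\sum_j2^{2j/p}k_j+\sum_\ell f(k_\ell,S_\ell)\le C(p)r.
\]
Finally, we always have $\Pi\le rM$, where $M=|\{i:\|Y_i\|>1\}|$ is binomial with mean at most $r^3$. By Cauchy--Schwarz, the exceptional event contributes at most $r(2r^6)^{1/2}r^{-3}\le2r$ to $\E\Pi$.
\end{proof}

\subsection{The spread part}

For $q=4$, the next lemma is essentially contained in \cite{Zhi,AZ}, whose choice of measures we follow.

\begin{lemma}\label{lem:spread}
Let $2\le q\le4$ and $b,\beta,t>0$, and let $Y$ be any random vector with $\E\|Y\|^q<\infty$. With probability at least $1-2e^{-t}$, for all $\|v\|\le1$,
\[
\Big|\sum_i\min\{\ip{Y_i}v^2,b\}-N\E\ip Yv^2\Big|\le b(\beta+t)+CNb^{1-q/2}\,\E\big(\ip Yv^2+\|Y\|^2/\beta\big)^{q/2}.
\]
\end{lemma}
\begin{proof}
Take $\mu=\mathcal N(0,I/\beta)^{\otimes2}$ and $\rho=\mathcal N(v,I/\beta)^{\otimes2}$, so that $\mathcal{KL}(\rho,\mu)\le\beta$. Put $\xi=\ip y{\theta_1}\ip y{\theta_2}/b$. Then
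\[
\E_\rho\xi=\ip yv^2/b,\qquad\E_\rho\xi^2=(\ip yv^2+\|y\|^2/\beta)^2/b^2,\qquad\E_\rho\xi^4\le9(\E_\rho\xi^2)^2.
\]
Let $\psi$ be the projection of $\R$ onto $[-1,1]$. Using $|\psi(x)-x|\le x^2/4$ and then Paley--Zygmund,
\[
|\psi(\E_\rho\xi)-\E_\rho\psi(\xi)|\le2\min\{1,\E_\rho\xi^2/2\}\le72\,\E_\rho\psi(\xi)^2.
\]
Hence $\pm\min\{\ip yv^2,b\}\le b\,\E_\rho F_\pm$, where $F_\pm=\pm\psi(\xi)+72\psi(\xi)^2$. Considering $|\xi|\le1$ and $|\xi|>1$ separately, we see that $e^{F_\pm}\le1\pm\xi+C|\xi|^{q/2}$. Therefore
\[
\E_\rho\log\E_Ye^{F_\pm}\le\pm\E\ip Yv^2/b+C\,\E_Y(\E_\rho\xi^2)^{q/4}.
\]
Apply Lemma \ref{lem:PB} to $F_+$ and to $F_-$.
\end{proof}

\subsection{Putting the two parts together}

Under \eqref{eq:norm}, Lemma \ref{lem:spread} with $q=p$, $b=4$ and $\beta=r$ bounds the spread part by $Cr+4t$ with probability at least $1-2e^{-t}$. Take $t=r$ for the tail bound, and integrate in $t$ for the expectation. Together with Lemma \ref{lem:peaky}, this proves Proposition \ref{prop:norm}.

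We turn to Theorem \ref{thm:BY}. For each power of two $r'\ge\max\{r,r_0(p)\}$, define $R=R(r')$ by $R^2=N\nu^2(r'/N)^{1-2/p}$. The smallest of these values satisfies $R^2\le C(p)N\nu^2(r/N)^{1-2/p}$, and consecutive values of $R^2$ differ by a factor of at most $2$.

Let $X'=X\ind{\|X\|\le R}$. The vector $Y=\sqrt{r'}X'/R$ satisfies \eqref{eq:norm} with $r'$ in place of $r$. Hence
\begin{equation}\label{eq:trunc}
\Big\|\sum_i(X_i'\otimes X_i'-\E X'\otimes X')\Big\|\le C(p)R^2
\end{equation}
holds in expectation, and also with probability at least $1-r'^{-2}$. Moreover $\Pr(\|X\|>R)\le r'/N$, so H\"older's inequality gives $N\|\E X\otimes X-\E X'\otimes X'\|\le R^2$.

With probability at least $1-1/(2r)$, the bound \eqref{eq:trunc} holds for all $r'$ at once. Choosing the smallest $r'$ with $R\ge\max_i\|X_i\|$ proves the first assertion.

For the second, let $M=\E\max_i\|X_i\|^2$ and choose the smallest $r'$ with $R^2\ge2M$. Then $\Pr(\max_i\|X_i\|\le R)\ge1/2$. Decomposing according to the first index with $\|X_i\|>R$, we get
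\[
M\ge\tfrac12N\,\E\|X\|^2\ind{\|X\|>R}.
\]
So the centered terms left out of \eqref{eq:trunc} have total expected norm at most $4M$. \qed

\section{Proof of Theorem \ref{thm:main}}\label{sec:main}

Put $s=\log(e/\delta)\ge1$. For $a\in\R_+^N$ and an integer $k\ge0$, define the trimmed sum
\[
T_k(a)=\frac1N\sum_{i>k}a_i^*=\frac1N\min_{|J|\le k}\sum_{i\notin J}a_i.
\]
It is monotone and positively homogeneous in $a$. If $\widetilde a$ and $a$ differ in at most $j\le k$ entries, then
\begin{equation}\label{eq:corr}
T_{k+j}(a)\le T_k(\widetilde a)\le T_{k-j}(a).
\end{equation}
For a vector $u$ and a positive definite matrix $A$, write
\[
\widetilde T_k(u)=T_k\big((\ip{\widetilde X_i}u^2)_i\big),\qquad\widetilde U_k(A)=T_k\big((\widetilde X_i^\top A^{-1}\widetilde X_i)_i\big).
\]
We identify a symmetric matrix with its quadratic form.

\begin{tcolorbox}
The estimator in Theorem \ref{thm:main}
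\begin{enumerate}
\item For $\lambda>0$, let $\widehat k(\lambda)$ be the least positive integer $k$ for which some $A\succeq0$ satisfies
\begin{equation}\label{eq:khat}
\begin{gathered}
u^\top Au\le2\widetilde T_k(u)+\lambda\|u\|^2\quad\text{for all }u,\\
k\ge2000\big(s+\eta N+\widetilde U_k(A+\lambda I)\big).
\end{gathered}
\end{equation}
Put $h_\lambda=\widetilde T_{\widehat k(\lambda)}$.
\item Find the least $\widehat\lambda\ge0$ for which some $B\succeq0$ satisfies
\[
\frac12\le\frac{u^\top(B+\lambda I)u}{h_\lambda(u)+\lambda\|u\|^2}\le2\qquad\text{for all }u\ne0,\ \lambda>\widehat\lambda.
\]
If there is none, output $0$. Otherwise fix such a $B$, and for a function $h$ put $\|h\|_\lambda=\sup_{u\ne0}|h(u)|/u^\top(B+\lambda I)u$.
\item For $\lambda>\widehat\lambda$, compute
\[
e_*(\lambda)=\inf_{A=A^\top}\ \sup_{\mu>\widehat\lambda}\ \min\{1,\sqrt{\mu/\lambda}\}\,\|A-h_\mu\|_\mu.
\]
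\item Choose a symmetric $\widehat A$ with $\|\widehat A-h_\lambda\|_\lambda\le50e_*(\lambda)$ for all $\lambda>\widehat\lambda$. Output its positive part $\widehat\Sigma=\widehat A_+$.
\end{enumerate}
\end{tcolorbox}

In step 1, $A=0$ works for large $k$. In step 2, the minimum is attained by compactness, and $\|h_\lambda\|_\lambda\le2$ for $\lambda>\widehat\lambda$. Hence $e_*\le2$. The matrix in step 4 exists by Lemma \ref{lem:merge} below. All conditions are semi-algebraic in the data, so the choices can be made measurably.

\subsection{Trimmed sums at all scales}

We begin with one scale. Bounds of this type are the core of \cite{OR}; we need one that is uniform in $k$.

\begin{lemma}\label{lem:one}
Let $W$, not necessarily centered, satisfy \eqref{eq:equiv} with the constants $\kappa(p)$ and $\kappa(q)$. Suppose $\|\E W\otimes W\|\le1$ and $\E\|W\|^2\le D$, where $D\ge1$ is an integer. For independent copies $W_1,\dots,W_N$, with probability at least $1-5e^{-D}$, for all $\|v\|\le1$ and $k\ge11D$,
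\[
\big|T_k\big((\ip{W_i}v^2)_i\big)-\E\ip Wv^2\big|\le C\kappa(q)^2\Big(\frac DN\Big)^{1-2/q}+C\min_{p'\in\{p,q\}}\kappa(p')^2\Big(\frac kN\Big)^{1-2/p'}.
\]
\end{lemma}
\begin{proof}
Write $a_i=\ip{W_i}v^2$ and $\alpha_j(p')=\kappa(p')^2(N/j)^{2/p'}$. For integers $j\ge D$, put
\[
\tau_j^2=\min\{\alpha_j(p),\alpha_j(q)\}+2(D/j)\alpha_j(q),\qquad b_j=12\alpha_j(q)\ge4\tau_j^2.
\]
Apply Lemmas \ref{lem:count} and \ref{lem:spread} with $\beta=t=j$, $\tau=\tau_j$ and $b=b_j$. By Markov's inequality, \eqref{eq:mink} and $(\E|g|^q)^{2/q}\le2$, both probabilities in Lemma \ref{lem:count} are at most $j/N$. So, with probability at least $1-\sum_{j\ge D}3e^{-j}\ge1-5e^{-D}$, for all $j\ge D$ and $\|v\|\le1$,
\[
a^*_{11j+1}\le4\tau_j^2,\qquad\Big|\sum_i\min\{a_i,b_j\}-N\E\ip Wv^2\Big|\le Cj\alpha_j(q).
\]
For $k\ge11D$ we get $NT_k(a)\le\sum_i\min\{a_i,b_D\}$, which proves the upper bound. The inequality $NT_k(a)\ge\sum_i\min\{a_i,b_k\}-kb_k$ proves the lower bound with $p'=q$. It remains to treat $p'=p>4$, where $q=4$. In this case
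\[
\sum_i\min\{a_i,b_D\}-NT_k(a)\le11Db_D+44\sum_{j=D}^k\tau_j^2\le CD\alpha_D(4)+Ck\alpha_k(p),
\]
because $\sum_{j\le k}j^{-2/p}\le2k^{1-2/p}$ and $\sum_{j\ge D}j^{-3/2}\le3D^{-1/2}$.
\end{proof}

Let $n(\lambda)=\dd(\lambda)+s+\eta N$. This function is continuous and decreases to $s+\eta N$ as $\lambda\to\infty$.

\begin{proposition}\label{prop:all}
There is an absolute constant $C_1$ such that, with probability at least $1-\delta$, the following holds for all $\lambda>0$ and all integers $k\in[50n(\lambda),10^4n(\lambda)]$:
\begin{enumerate}
\item[(a)] $|\widetilde T_k(u)-u^\top\Sigma u|\le C_1\eps(\lambda)\,u^\top(\Sigma+\lambda I)u$ for all $u$;
\item[(b)] if $C_1\eps(\lambda)\le1/2$, then $(\dd(\lambda)-1)/4\le\widetilde U_k(\Sigma+\lambda I)\le3(\dd(\lambda)+1)$.
\end{enumerate}
\end{proposition}
\begin{proof}
For $j\ge0$, let
\[
\mu_j=\inf\{\lambda>0:\dd(\lambda)\le2^j\},\qquad W^{(j)}=(\Sigma+\mu_jI)^{-1/2}X,\qquad D_j=\lceil2^j+s+1\rceil.
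\]
If $\mu_j=0$, the inverse is taken on the range of $\Sigma$, which contains $X$ almost surely. We have $\E\|W^{(j)}\|^2\le2^j$, with equality if $\mu_j>0$. Apply Lemma \ref{lem:one} with $D=D_j$ to $W^{(j)}$. Apply it also to the scalar $\|W^{(j)}\|/(\E\|W^{(j)}\|^2)^{1/2}$, which is allowed by \eqref{eq:mink}. The total failure probability is at most $10\sum_je^{-D_j}\le\delta$.

Given $\lambda$, take the least $j$ with $\dd(\lambda)\le2^j$. Then $\mu_j\le\lambda$, $2^j\le2\dd(\lambda)+1$ and $D_j\le4(\dd(\lambda)+s)$. Both integers $k\pm\lfloor\eta N\rfloor$ lie between $11D_j$ and $Cn(\lambda)$. For them the error in Lemma \ref{lem:one} is at most $C_1\eps(\lambda)$: use $p'=q$ if $\eta N\le\dd(\lambda)+s$, and $p'=p$ otherwise.

Part (a) now follows from \eqref{eq:corr} and the identity $\ip Xu=\ip{W^{(j)}}{(\Sigma+\mu_jI)^{1/2}u}$. The upper bound in (b) follows from \eqref{eq:corr} and $X^\top(\Sigma+\lambda I)^{-1}X\le\|W^{(j)}\|^2$. The lower bound is trivial if $j=0$. If $j\ge1$, then $\mu_{j-1}>\lambda$, so $X^\top(\Sigma+\lambda I)^{-1}X\ge\|W^{(j-1)}\|^2$. The last variable has mean $2^{j-1}\ge\dd(\lambda)/2$, and we conclude in the same way.
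\end{proof}

\subsection{Estimating the trimming level}

From now on we work on the event of Proposition \ref{prop:all}. Put $c_1=1/(2C_1)$.

\begin{lemma}\label{lem:level}
If $\eps(\lambda)\le c_1$, then $50n(\lambda)\le\widehat k(\lambda)\le10^4n(\lambda)$. In particular,
\begin{equation}\label{eq:h}
|h_\lambda(u)-u^\top\Sigma u|\le C_1\eps(\lambda)\,u^\top(\Sigma+\lambda I)u\qquad\text{for all }u.
\end{equation}
\end{lemma}
\begin{proof}
By (a) and (b), the pair $A=\Sigma$, $k=\lceil8000n(\lambda)\rceil$ satisfies \eqref{eq:khat}. This gives the upper bound.

Suppose that some pair $(A,k)$ with $k<50n(\lambda)$ satisfies \eqref{eq:khat}. Since $k>50(s+\eta N)$, there is $\mu>\lambda$ with $k=50n(\mu)$. Also $\eps(\mu)\le\eps(\lambda)\le c_1$. By (a) at the scale $\mu$, we have $\widetilde T_k(u)\le\frac32u^\top(\Sigma+\mu I)u$, and hence $A+\lambda I\preceq5(\Sigma+\mu I)$. By (b),
\[
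\widetilde U_k(A+\lambda I)\ge\tfrac15\widetilde U_k(\Sigma+\mu I)\ge(\dd(\mu)-1)/20.
\]
As $s\ge1$, the second condition in \eqref{eq:khat} yields $k\ge100n(\mu)$, a contradiction.
\end{proof}

\subsection{Merging the scales}

The two lemmas of this subsection are deterministic. For $\mu>0$, let $P_\mu$ be the spectral projection of $B$ corresponding to $[\mu,\infty)$, and let $Q_\mu=I-P_\mu$.

\begin{lemma}\label{lem:split}
Let $M$ be symmetric, $\lambda,\mu>0$, $P=P_\mu$ and $Q=Q_\mu$. Then
\begin{align*}
\|PMP\|_\lambda&\le2\|M\|_\mu,&\|M-PMP\|_\lambda&\le3\sqrt{\mu/\lambda}\,\|M\|_\mu\quad\text{if }\lambda\ge\mu,\\
\|QMQ\|_\lambda&\le2(\mu/\lambda)\|M\|_\mu,&\|M-QMQ\|_\lambda&\le3\sqrt{\mu/\lambda}\,\|M\|_\mu\quad\text{if }\lambda\le\mu.
\end{align*}
\end{lemma}
\begin{proof}
We have $\|M\|_\lambda=\|(B+\lambda I)^{-1/2}M(B+\lambda I)^{-1/2}\|$. The matrix $O=(B+\lambda I)^{-1/2}(B+\mu I)^{1/2}$ commutes with $P$ and satisfies
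\[
\|OP\|^2\le2,\qquad\|OQ\|^2\le2\mu/\lambda,\qquad\|O\|^2\le\max\{1,\mu/\lambda\}.
\]
It remains to write $M-PMP=QM+PMQ$ and $M-QMQ=PM+QMP$.
\end{proof}

In the definition of $e_*(\lambda)$, the best matrix depends on $\lambda$. The next lemma shows that one matrix is nearly best for every $\lambda$.

\begin{lemma}\label{lem:merge}
There is a symmetric $\widehat A$ with $\|\widehat A-h_\lambda\|_\lambda\le50e_*(\lambda)$ for all $\lambda>\widehat\lambda$.
\end{lemma}
\begin{proof}
By compactness, it suffices to prove this for $\lambda$ in an arbitrary interval $[\alpha,\omega]\subset(\widehat\lambda,\infty)$, with $e=e_*+\zeta$ in place of $e_*$, where $\zeta>0$ is arbitrary. By definition, $e(\lambda)$ is non-increasing and $\sqrt\lambda\,e(\lambda)$ is non-decreasing. In particular, $e$ is continuous.

Set $\lambda_1=\omega$ and write $e_n=e(\lambda_n)$. While $\lambda_n>\alpha$, let $\lambda_{n+1}$ be the largest $\lambda\in[\alpha,\lambda_n]$ with
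\begin{equation}\label{eq:nodes}
e(\lambda)\ge2e_n\qquad\text{and}\qquad\sqrt\lambda\,e(\lambda)\le\tfrac12\sqrt{\lambda_n}\,e_n.
\end{equation}
If there is no such $\lambda$, put $\lambda_{n+1}=\alpha$. The sequence is finite, since \eqref{eq:nodes} implies $\lambda\le\lambda_n/16$.

Let $E_n(\lambda)=e_n\max\{1,\sqrt{\lambda_n/\lambda}\}$. At each step, either $e_{n+1}\le2e_n$ or $\sqrt{\lambda_n}e_n\le2\sqrt{\lambda_{n+1}}e_{n+1}$. On $[\lambda_{n+1},\lambda_n]$ we have $E_{n+1}\le2e$ in the first case and $E_n\le2e$ in the second. Thus
\begin{equation}\label{eq:env}
\min_nE_n\le2e\qquad\text{on }[\alpha,\omega].
\end{equation}

Since $e_n>e_*(\lambda_n)$, there is a symmetric $A_n$ with $\|A_n-h_\lambda\|_\lambda\le E_n(\lambda)$ for all $\lambda>\widehat\lambda$. Fix $n$, and put $M=A_{n+1}-A_n$ and $\mu=\lambda_ne_n^2/e_{n+1}^2\in[\lambda_{n+1},\lambda_n]$. Then
\[
\|M\|_\lambda\le E_n(\lambda)+E_{n+1}(\lambda)\le2e_{n+1}\max\{1,\sqrt{\mu/\lambda}\}.
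\]
Write $M=U_n+V_n$ with $U_n=P_\mu MP_\mu$. For all $\lambda>\widehat\lambda$,
\[
\|U_n\|_\lambda\le4e_{n+1},\qquad\|V_n\|_\lambda\le6e_{n+1}\sqrt{\mu/\lambda}=6e_n\sqrt{\lambda_n/\lambda}.
\]
The first bound, and the second for $\lambda\ge\mu$, come from Lemma \ref{lem:split}. The second for $\lambda<\mu$ is the triangle inequality. Now define
\[
\widehat A=A_m-\sum_{n<m}U_n+\sum_{n\ge m}V_n.
\]
This matrix does not depend on $m$, because $A_{m+1}-A_m=U_m+V_m$. Since \eqref{eq:nodes} holds at every step except possibly the last, we have $\sum_{n<m}e_{n+1}\le3e_m$ and $\sum_{n\ge m}\sqrt{\lambda_n}e_n\le2\sqrt{\lambda_m}e_m$, where $n$ runs over the steps. Hence, for every $m$,
\[
\|\widehat A-h_\lambda\|_\lambda\le E_m(\lambda)+12e_m+12e_m\sqrt{\lambda_m/\lambda}\le25E_m(\lambda).
\]
Minimize over $m$ and use \eqref{eq:env}.
\end{proof}

\subsection{End of the proof}

Let $\lambda_*=\inf\{\lambda>0:\eps(\lambda)\le c_1\}$. We may assume that this set is non-empty. By \eqref{eq:h}, the matrix $\Sigma$ meets the constraints of step 2 for all $\lambda>\lambda_*$. Hence $\widehat\lambda\le\lambda_*$, and for $\lambda>\lambda_*$,
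\begin{equation}\label{eq:pilot}
\tfrac14(\Sigma+\lambda I)\preceq B+\lambda I\preceq3(\Sigma+\lambda I),\qquad\|\Sigma-h_\lambda\|_\lambda\le4C_1\eps(\lambda).
\end{equation}
The function $\eps$ is non-increasing. Since $\lambda\dd(\lambda)$ is non-decreasing and $1-2/q\le1/2$, the function $\sqrt\lambda\,\eps(\lambda)$ is non-decreasing. Together these facts say that
\begin{equation}\label{eq:mono}
\min\{1,\sqrt{\mu/\lambda}\}\,\eps(\mu)\le\eps(\lambda)\qquad\text{for all }\lambda,\mu>0.
\end{equation}

We claim that $e_*(\lambda)\le28C_1\eps(\lambda)$ for $\lambda>\lambda_*$. If $\lambda_*=0$, take $A=\Sigma$ in step 3 and use \eqref{eq:pilot} and \eqref{eq:mono}.

If $\lambda_*>0$, we must allow for scales $\mu\le\lambda_*$, at which $h_\mu$ may be inaccurate. Take
\[
A=\Sigma-Q_{\lambda_*}\Sigma Q_{\lambda_*}.
\]
By continuity, $\eps(\lambda_*)=c_1$ and $\|\Sigma\|_{\lambda_*}\le4$. By \eqref{eq:mono}, $\sqrt{\lambda_*/\mu}\le2C_1\eps(\mu)$ for $\mu\ge\lambda_*$. Lemma \ref{lem:split} and the bound $\|h_\mu\|_\mu\le2$ give
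\[
\|A-h_\mu\|_\mu\le
\begin{cases}
4C_1\eps(\mu)+8\lambda_*/\mu\le20C_1\eps(\mu),&\mu>\lambda_*,\\
12\sqrt{\lambda_*/\mu}+2\le14\sqrt{\lambda_*/\mu},&\widehat\lambda<\mu\le\lambda_*.
\end{cases}
\]
Multiply by $\min\{1,\sqrt{\mu/\lambda}\}$. The first line becomes at most $20C_1\eps(\lambda)$ by \eqref{eq:mono}. The second becomes $14\sqrt{\lambda_*/\lambda}\le28C_1\eps(\lambda)$. This proves the claim.

By step 4 and \eqref{eq:pilot}, there is an absolute constant $C_2$ such that, for all $\lambda>\lambda_*$,
\[
-C_2\eps(\lambda)(\Sigma+\lambda I)\preceq\widehat A-\Sigma\preceq C_2\eps(\lambda)(\Sigma+\lambda I).
\]
Let $c=\min\{c_1/2,1/(2C_2)\}$ and suppose that $\eps(\lambda)\le c$. Then $\lambda>\lambda_*$ and $\widehat A\succeq-C_2\eps(\lambda)\lambda I$. Therefore $0\preceq\widehat A_+-\widehat A\preceq C_2\eps(\lambda)\lambda I$, and Theorem \ref{thm:main} follows with $C=2C_2$. \qed

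\section{Optimality}\label{sec:opt}

Suppose that $I\preceq\Sigma\preceq3I$ in $\R^D$. Then $\dd(1)$ is of order $D$, and the error of Theorem \ref{thm:main} at $\lambda=1$ is comparable to the operator norm error. Multiplying the data by $\sqrt\lambda$ moves this example to any other scale. So a lower bound for such $\Sigma$ shows that $\eps(\lambda)$ cannot be improved in the minimax sense, even by an estimator designed for a single $\lambda$.

For $p>4$, such lower bounds are discussed in \cite[Section 5]{AZ} and \cite{ORT}; they match up to factors depending on $p$ and $\kappa(p)$. For $p\le4$, standard testing arguments give a match up to absolute constants.

\begin{proposition}\label{prop:lower}
Let $2<p\le4$, $\kappa\ge1$, $\delta\le1/4$, and let $D\ge1$ be an integer. Suppose that
\[
\eps_0=\kappa^2\Big(\frac{D+\log(1/\delta)}N+\eta\Big)^{1-2/p}\le1.
\]
For every estimator there are a zero mean distribution on $\R^D$ with $\kappa(p)\le4\kappa$ and $I\preceq\Sigma\preceq3I$, and an $\eta$-corruption, for which $\|\widehat\Sigma-\Sigma\|\ge c\eps_0$ with probability greater than $\delta$.
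\end{proposition}
\begin{proof}
Let $\alpha>0$ be such that $\Delta=\kappa^2\alpha^{1-2/p}\le1$; note that $\alpha\le\Delta$. For a unit vector $\theta$, put
\[
P_0=\mathcal N(0,I),\qquad P_\theta=(1-\alpha)P_0+\alpha\,\mathcal N\big(0,(\Delta/\alpha)(I+\theta\otimes\theta)\big).
\]
The covariance of $P_\theta$ is $\Sigma_\theta=(1-\alpha+\Delta)I+\Delta\,\theta\otimes\theta$. Thus $I\preceq\Sigma_\theta\preceq3I$ and $\|\Sigma_\theta-I\|\ge\Delta$. The $p$-th moment of each unit marginal is at most $(1+2^{p/2}\kappa^p)\E|g|^p$, so $\kappa(p)\le4\kappa$. It suffices to force an error of order $\Delta$ for each of three values of $\alpha$.

\emph{Confidence.} Take $\alpha=\log(1/\delta)/(4N)$, so that $P_\theta^{\otimes N}\ge(1-\alpha)^NP_0^{\otimes N}\ge\sqrt\delta\,P_0^{\otimes N}$. Suppose $\|\widehat\Sigma-I\|<\Delta/2$ with probability at least $1-\delta$ under $P_0$. Then under $P_\theta$ the error exceeds $\Delta/2$ with probability at least $\sqrt\delta(1-\delta)>\delta$.

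\emph{Corruption.} If $\eta>0$, take $\alpha=\eta/4$. With probability at least $3/4$, at most $\eta N$ points come from the second component of $P_\theta$, and the adversary redraws them from $P_0$. An estimator that is accurate under $P_0$ as above then errs by more than $\Delta/2$ with probability at least $3/4-\delta>\delta$.

\emph{Dimension.} We may assume that $D$ exceeds an absolute constant, since otherwise the confidence term dominates. For some absolute $c_0\in(0,1)$, there are at least $e^{c_0D}$ unit vectors with $|\ip\theta{\theta'}|\le1/2$ for all distinct pairs. For these, $\|\Sigma_\theta-\Sigma_{\theta'}\|\ge3\Delta/4$. By convexity, $\mathcal{KL}(P_\theta,P_{\theta'})\le\alpha/4$. With $\alpha=c_0D/N$, Fano's inequality gives an error of at least $3\Delta/8$ with probability at least $1/2$.
\end{proof}

With $\eta=0$ and $\delta=1/4$, Proposition \ref{prop:lower} also shows that no estimator can improve the term $\nu^2(r/N)^{1-2/p}$ of Theorem \ref{thm:BY}. The other term is unavoidable for the sample covariance matrix of every distribution. Indeed, by symmetrization and Jensen's inequality, its expected error is at least $(\E\max_i\|X_i\|^2-\nu^2)/(2N)$.

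\end{document}
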